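\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bangle}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\title{Ricci Flows Coming Out of Round Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bryant's expander is the only expanding Ricci soliton asymptotic to a given cone over a round sphere. This holds in all dimensions $n\geq3$ and for all cone angles, with no curvature sign, topological, or gradient hypothesis. More generally, it is the only Ricci flow that comes out of the cone with scale-invariant curvature and diameter bounds.
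\end{abstract}

\maketitle

\section{Introduction}

An expanding Ricci soliton is a complete connected Riemannian manifold $(M^n,g)$ with a vector field $X$ satisfying $2\Ric+g=\sL_Xg$. It is called gradient if $X=\nabla f$. Writing $\Phi_\tau$ for the flow of $-X$, the metrics $g(t)=t\Phi_{\log t}^*g$ form a Ricci flow, whose initial condition is the asymptotic cone of $g$ when there is one. Expanders are thus the basic models for the way the flow leaves a conical singularity.

A cone need not determine its flow. Angenent--Knopf \cite{AK} found cones admitting many different expanders, and Deruelle--Ozuch--Schulze \cite{DOS} constructed flows out of cones that are not self-similar. We consider the round cones
\[
\cC=(0,\infty)\times S^{n-1},\qquad g_c=dr^2+c^2r^2g_{S^{n-1}},\qquad c>0,\quad n\geq3 .
\]
Each is the asymptotic cone of a rotationally symmetric gradient expander on $\RR^n$, due to Bryant \cite{Bry} and reviewed in the appendix. It is positively curved for $c<1$, flat for $c=1$, and negatively curved for $c>1$.

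Chodosh \cite{Cho}, building on Brendle's work on steady solitons \cite{Bre}, proved that a gradient expander with positive sectional curvature which is asymptotic to $g_c$, $c\le1$, is rotationally symmetric. Deruelle \cite{Der16} proved existence and uniqueness for more general cones in the class of positive curvature operator. In dimension three, a gradient expander is positively curved as soon as its cone is \cite{CMZ,CX}. For all $n$ and $c$, Law \cite[Theorem 1.5]{Law} replaced Chodosh's curvature hypothesis by a bound on the dimension of the kernel of the stability operator, and left open whether that bound can be dropped. Deruelle \cite[Remark 1.14]{Der15} asked whether rigidity or stability breaks down at some finite $c>1$.

We use the following weak notion of asymptotics, which is implied by those of \cite{Cho,Law}.

\begin{defi}\label{defi:sol}
An expanding soliton $(M,g,X)$ is \emph{asymptotic to $g_c$} if, for some $p\in M$, we have $|\Rm|\leq C(1+d(p,\cdot))^{-2}$ and, for some $t_i\to0$, the spaces $(M,t_ig,p)$ converge in the pointed Gromov--Hausdorff sense to the completion of $(\cC,g_c)$, based at the vertex.
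\end{defi}

\begin{theo}\label{theo:sol}
Let $n\geq3$ and $c>0$. Every expanding soliton $(M^n,g,X)$ asymptotic to $g_c$ is isometric to Bryant's expander with this asymptotic cone. In particular, it is rotationally symmetric, and it is gradient after subtracting a Killing field from $X$.
\end{theo}

Self-similarity is not needed either.

\begin{defi}\label{defi:flow}
A complete Ricci flow $g(t)$, $t\in(0,T)$, on a connected manifold $M^n$ \emph{comes out of $g_c$} if $\cC$ is identified with an open subset of $M$ and, for some constant $\Lambda$,
\begin{enumerate}
\item $g(t)\to g_c$ in $C^\infty_{\mathrm{loc}}(\cC)$ as $t\to0$;
\item $|\Rm_{g(t)}|\leq\Lambda/t$;
\item the set $M\setminus\{r>\sqrt t\}$ has diameter at most $\Lambda\sqrt t$ in $(M,g(t))$.
\end{enumerate}
\end{defi}

\begin{theo}\label{theo:flow}
Let $n\geq3$ and $c>0$. If $(M^n,g(t))$ comes out of $g_c$, then there is a diffeomorphism $\Theta:M\to\RR^n$ with $g(t)=\Theta^*\bar g(t)$ for all $t\in(0,T)$, where $\bar g(t)$ is the flow of Bryant's expander asymptotic to $g_c$.
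\end{theo}

The constant $\Lambda$ need not be small. Condition (3) says that the rest of $M$ collapses to the vertex at the parabolic rate. All three conditions hold for the solitons of Definition \ref{defi:sol}. For general flows, we do not know whether (2) or (3) can be omitted. The sphere cannot be replaced by its quotients, since the flat cones $\mathbb C^m/\mathbb Z_k$, $k>m$, admit non-flat expanders \cite{FIK}.

The closest earlier work in method is that of Chan--Lai \cite{CL}, who characterize the steady Bryant soliton by its cylindrical asymptotics. They compare the scalar curvature with that of the model and then apply the positive mass theorem to a conformal metric, an idea going back to the uniqueness theory of static spacetimes \cite{BM,BS}. Sections \ref{sect:max} and \ref{sect:mass} follow this scheme for gradient expanders. Chan--Lai slide translates of a single profile. We slide through the whole Bryant family instead, and a separate barrier starts the process when the scalar curvature is negative. To pass to arbitrary flows, we use a relative version of the entropy of Feldman--Ilmanen--Ni \cite{FIN}. A relative entropy for a pair of Ricci expanders was defined by Deruelle--Schulze \cite{DS}, and Bernstein--Wang \cite{BeW} used an analogous quantity for mean curvature flows out of cones.

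The paper is organized as follows. In Section \ref{sect:asympt} we show that solitons give flows out of the cone, and that every such flow agrees with Bryant's up to a Gaussian error. Section \ref{sect:max} proves a sharp lower bound for the scalar curvature of a gradient expander, and Section \ref{sect:mass} deduces uniqueness among gradient expanders. The entropy is treated in Section \ref{sect:entropy}. In Section \ref{sect:proof} we show that all of Bryant's expanders are strictly linearly stable, and we prove the two theorems. The appendix establishes the facts about the Bryant family that we use.

\section{Asymptotic geometry}\label{sect:asympt}

We write $\Delta_f=\Delta+\nabla_{\nabla f}$, $\Div_f=e^{-f}\Div e^f$ and $\Rm(h)_{ik}=R_{ijkl}h_{jl}$, so that $\Rm(g)=\Ric$. On a gradient expander we normalize $f$ by Hamilton's identity $|\nabla f|^2+R=f$, and we set
\[
u=R+\frac n2,\qquad v=f+\frac n2 .
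\]
The standard soliton identities become
\begin{equation}\label{eq:ids}
\begin{gathered}
\Delta v=u,\qquad |\nabla v|^2=v-u,\qquad \Delta_fv=v,\\
\nabla u=\nabla v-2\nabla^2f(\nabla v),\qquad \Delta_fu=u-2|\nabla^2f|^2 .
\end{gathered}
\end{equation}

Bryant's expanders are parametrized by the value $s>0$ of $u$ at the origin, and have asymptotic cones $g_{c(s)}$. Fix $c>0$. By Proposition \ref{prop:bryant} there is a smallest $\bar s$ with $c(\bar s)=c$, and $c(s)>c$ for $s<\bar s$. We denote the corresponding soliton by $(\RR^n,\bar g,\bar f)$. (Theorem \ref{theo:sol} will show that no other $s$ has $c(s)=c$.)

The first lemma is familiar for gradient solitons; compare \cite{CD}.

\begin{lemm}\label{lemm:sol-to-flow}
If $(M,g,X)$ is asymptotic to $g_c$, then $X$ is complete and $g(t)=t\Phi^*_{\log t}g$ comes out of $g_c$. Moreover, $X(r)=r/2$.
\end{lemm}

\begin{proof}
Let $d=d(p,\cdot)$. Along a minimizing geodesic from $p$ with unit tangent $e$, the derivative of $\bangle{X,e}$ is $\frac12+\Ric(e,e)$. By the curvature decay, $|\bangle{X,e}-d/2|\leq C$. So along an integral curve of $X$, the derivative of $d$ is $d/2+O(1)$ almost everywhere. Hence $X$ is complete, and
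\[
r=\lim_{\tau\to\infty}e^{-\tau/2}\,d\circ\Phi_{-\tau}
\]
is a continuous function with $|r-d|\leq C$ and $r\circ\Phi_{\log t}=r/\sqrt t$. Since $\Phi_{\log t}$ is an isometry from $g(t)$ to $tg$, we get $|\Rm_{g(t)}|\leq C/(t+r^2)$, and $\{r\leq\sqrt t\}$ has $g(t)$-diameter at most $C\sqrt t$. It remains to identify $\Omega=\{r>0\}$ with $\cC$ and to check (1).

By the curvature bound, $g(t)$ converges locally uniformly on $\Omega$ to a continuous metric $g(0)$. Thus $d_{g(t)}\to d_{g(0)}$ uniformly near each point of $\Omega$, and distinct points of $\Omega$ stay a definite distance apart. Compose $\Phi_{\log t_i}$ with the Gromov--Hausdorff approximations from Definition \ref{defi:sol}. By Arzel\`a--Ascoli, a subsequence of these maps converges to a map $\iota:\Omega\to\cC$ which preserves $r$, is injective, and locally preserves distances. The approximations are almost onto and the sets $\{k^{-1}\leq r\leq k\}\subset\Omega$ are compact, so $\iota$ is onto and is a homeomorphism.

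We now use \cite[Theorem 1.6]{DSS}: a local Ricci flow with $\Ric\geq-C$ and $|\Rm|\leq C/t$, whose limiting distance at $t=0$ is locally isometric to a smooth Riemannian manifold, extends smoothly to $t=0$. So $g(t)\to g(0)$ smoothly on $\Omega$, and $\iota$ is a smooth isometry by the Myers--Steenrod theorem.
\end{proof}

In particular, Bryant's flow $\bar g(t)$ comes out of $g_c$. By rotational symmetry, its soliton field is orthogonal to the level sets of $r$ at all times. It therefore equals $\frac r2\partial_r$ on $\cC$.

\begin{lemm}\label{lemm:gauss}
If $g(t)$ comes out of $g_c$, then there are constants $r_0\geq1$ and $C_k$ such that on $\{r\geq r_0\sqrt t\}$ we have $\frac12g_c\leq g(t)\leq2g_c$ and
\begin{align}
|\nabla^k(g(t)-g_c)|&\leq C_k\,t\,r^{-2-k},\label{eq:poly}\\
|\nabla^k(g(t)-\bar g(t))|&\leq C_k\,r^{-k}e^{-r^2/6t}.\label{eq:gauss}
\end{align}
Here norms and derivatives are taken with respect to $g_c$.
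\end{lemm}

\begin{proof}
By scaling, it suffices to prove the estimates at $r=1$ for $t\leq t_0$, with $t_0$ and all constants depending only on $n$, $c$ and $k$. We use pseudolocality in the form \cite[Theorem 1.2]{Lu}: in a complete flow of bounded curvature, a curvature bound and a lower volume bound on an initial ball give a curvature bound at its center for a definite time. Applying it from initial times tending to $0$ bounds the curvature on $\{\frac1{100}\leq r\leq3\}$ for $t\leq t_0$. Shi's estimates with smooth initial data \cite[Theorem 3.29]{MT} then bound all derivatives on smaller annuli. Integrating the flow equation gives \eqref{eq:poly}.

Let $h$, $\Gamma$ and $\mathcal R$ be the differences of the metrics, connections and curvature tensors of $g(t)$ and $\bar g(t)$. They vanish at $t=0$. As computed by Kotschwar \cite{Kot14}, on $\{\frac1{50}\leq r\leq2\}$ and with respect to $g(t)$,
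\begin{gather*}
|\partial_th|\leq C|\mathcal R|,\qquad |\partial_t\Gamma|\leq C(|h|+|\Gamma|+|\nabla\mathcal R|),\\
|\partial_t\mathcal R-\Delta\mathcal R-\Div\Xi|\leq C(|h|+|\Gamma|+|\mathcal R|),
\end{gather*}
where $|\Xi|\leq C(|h|+|\Gamma|)$. Put $\xi=\max\{0,0.95-|r-1|\}$, and let $\zeta$ be a cutoff function supported in this annulus and equal to $1$ on the support of $\xi$. For $m>0$, consider
\[
I(t)=\int\zeta^2e^{2m\xi}\left(|h|^2+|\Gamma|^2+|\mathcal R|^2\right)dV_{g(t)} .
\]
Decreasing $t_0$, we may assume $|\nabla\xi|^2\leq1.01$. Differentiate $I$ and integrate by parts. The terms containing $\nabla\zeta$ are supported where $\xi=0$, so they are bounded. The remaining terms involving $m$ are at most
\[
4m|\nabla\xi||\mathcal R|\left(|\nabla\mathcal R|+|\Xi|\right)\leq1.9|\nabla\mathcal R|^2+\tfrac94m^2|\mathcal R|^2+C|\Xi|^2 .
\]
The good term $-2|\nabla\mathcal R|^2$ absorbs all occurrences of $\nabla\mathcal R$. Hence $I'\leq(\frac94m^2+C)I+C$ with $C$ independent of $m$, and so $I(t)\leq Ce^{9m^2t/4}$. Since $\xi\geq0.9$ for $|r-1|\leq0.05$, the choice $m=2/(5t)$ gives
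\[
\int_{\{|r-1|\leq0.05\}}|h|^2\leq Ce^{-0.36/t}.
\]
As $0.18>1/6$, interpolation with the bounds on higher derivatives yields \eqref{eq:gauss}.
\end{proof}

Applied to $\bar g=\bar g(1)$, estimate \eqref{eq:poly} shows that $\bar f=|\nabla\bar f|^2+R_{\bar g}=r^2/4+O(1)$, and that all derivatives of $\bar f$ grow at most polynomially.

We call a tensor on $\{r>r_0\}$ \emph{rapidly decaying} if it and each of its derivatives are $O(e^{-\kappa r^2})$ for every $\kappa<1/6$. Since $\frac13>\frac14$, a product of two such tensors is integrable against $e^{\bar f}$. This will justify all of our integrations by parts.

\section{A maximum principle for the scalar curvature}\label{sect:max}

On the Bryant soliton with parameter $s$, we have $u=U_s(v)$ and $\nabla^2f=\mu g+\beta\,dv\otimes dv$, where $U_s,\mu,\beta$ are smooth functions of $v\in[s,\infty)$; see Proposition \ref{prop:bryant}. Write $U=U_s$, $w=v-U$ and $\lambda=\mu+\beta w$. Thus $\lambda$ is the radial eigenvalue of $\nabla^2f$, and \eqref{eq:ids} gives
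\begin{equation}\label{eq:ode}
\begin{gathered}
U=\lambda+(n-1)\mu,\qquad U'=1-2\lambda,\\
vU'+wU''=U-2\lambda^2-2(n-1)\mu^2 .
\end{gathered}
\end{equation}
We transplant these functions to any other gradient expander by composing them with its function $v$. The following is the expanding analogue of an identity of Chan--Lai \cite{CL}.

\begin{lemm}\label{lemm:identity}
On a gradient expander with $v\geq s$, the function $q=u-U_s(v)$ satisfies
\[
\Delta_fq-2\beta\bangle{\nabla v,\nabla q}-(1+U''-4\mu+2\beta^2q)\,q=-2\,|\nabla^2f-\mu g-\beta\,dv\otimes dv|^2 .
\]
If $v$ is proper, $q\geq0$, and $q$ vanishes at some point, then the expander is the Bryant soliton with parameter $s$.
\end{lemm}

\begin{proof}
Put $H=\nabla^2f$ and $H_0=\mu g+\beta\,dv\otimes dv$. By \eqref{eq:ids} and \eqref{eq:ode},
\[
|\nabla v|^2=w-q,\qquad H(\nabla v,\nabla v)=\lambda(w-q)-\tfrac12\bangle{\nabla v,\nabla q}.
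\]
Using $\tr H=U+q$, we find
\begin{align*}
\bangle{H,H_0}&=\lambda^2+(n-1)\mu^2+(\mu-\beta\lambda)q-\tfrac\beta2\bangle{\nabla v,\nabla q},\\
|H_0|^2&=(\lambda-\beta q)^2+(n-1)\mu^2 .
\end{align*}
Therefore
\[
|H|^2=|H-H_0|^2+\lambda^2+(n-1)\mu^2+2\mu q-\beta^2q^2-\beta\bangle{\nabla v,\nabla q}.
\]
Inserting this in $\Delta_fq=u-2|H|^2-vU'-(w-q)U''$ and using \eqref{eq:ode} proves the identity.

If $q\geq0$ has a zero, the strong maximum principle gives $q\equiv0$. Then $H=H_0$ and $|\nabla v|^2=w(v)$. So the critical points of $v$ are the points where $v=s$, and each is a nondegenerate minimum. There is exactly one, because $v$ is proper and $M$ is connected. Write the Bryant metric as $d\rho^2+a(\rho)^2g_{S^{n-1}}$. The transplanted function $\rho(v)$ has unit gradient, so it is the distance from the critical point, and its Hessian is $(\dot a/a)(g-d\rho^2)$. Integrating in normal coordinates gives $g=d\rho^2+a(\rho)^2g_{S^{n-1}}$.
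\end{proof}

Let $\sigma(s)=\frac14(n-1)(n-2)(c(s)^{-2}-1)$ be the limit of $vR$ at infinity on the Bryant soliton with parameter $s$. By the choice of $\bar s$, we have $\sigma(s)<\sigma(\bar s)$ for $s<\bar s$. The next result does not require a round link.

\begin{prop}\label{prop:compare}
Let $(M,g,f)$ be a noncompact gradient expander with $v\to\infty$ and $\liminf vR\geq\sigma(\bar s)$ at infinity. Then $v\geq\bar s$ and $u\geq U_{\bar s}(v)$ on $M$.
\end{prop}

\begin{proof}
We have $\liminf u\geq n/2$ at infinity and $\Delta_fu\leq u-\frac2nu^2$. The strong maximum principle gives $\inf u>0$. Consider the set
\[
J=\{s\in(0,\bar s]:\ v\geq s\text{ and }u\geq U_s(v)\text{ on }M\}.
\]

We first show that $J$ contains any $s<\min\{\inf u,\bar s,n/2\}$. Certainly $v\geq u>s$. By Proposition \ref{prop:bryant}(d), $U=U_s$ is increasing and $U'+U''>0$ on $(s,\infty)$. Extend $U$ by the constant $s$ to $(-\infty,s]$. The functions
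\[
q_\theta=u-U(v-\theta),\qquad\theta\geq0,
\]
are nondecreasing in $\theta$. Since $\sigma(s)<\sigma(\bar s)$, there is $v_1$ such that they are all positive on $\{v\geq v_1\}$. For $\theta\geq v_1$, they are positive everywhere.

Suppose $q_0$ is negative somewhere. Then for some $\theta>0$, the function $q_\theta$ attains the minimum value $0$. At a minimum point, $x:=v-\theta>s$, because $u>s$. Evaluating the model functions at $x$, we have there $|\nabla v|^2=w+\theta>0$ and $\nabla u=U'\nabla v$. By \eqref{eq:ids} and \eqref{eq:ode}, $\nabla v$ is an eigenvector of $\nabla^2f$ with eigenvalue $\lambda$. The trace of $\nabla^2f$ is $\lambda+(n-1)\mu$, so $|\nabla^2f|^2\geq\lambda^2+(n-1)\mu^2$. Hence
\begin{align*}
0\leq\Delta_fq_\theta&\leq U-2\lambda^2-2(n-1)\mu^2-(x+\theta)U'-(w+\theta)U''\\
&=-\theta(U'+U'')<0 .
\end{align*}
This contradiction shows that $s\in J$.

By continuity, $J$ has a largest element, which we now call $s$. Suppose $s<\bar s$. By the locally uniform asymptotics in Proposition \ref{prop:bryant}(c), there is $v_1$ such that $u>U_{s'}(v)$ on $\{v\geq v_1\}$ for all $s'$ near $s$. In particular, $u-U_s(v)$ is not identically zero, so it is positive everywhere by Lemma \ref{lemm:identity} and the strong maximum principle. This also forces $v>s$, since a point with $v=s$ would have $u\leq v=U_s(s)$. Both strict inequalities persist on the compact set $\{v\leq v_1\}$ when $s$ is increased slightly. This contradicts the maximality of $s$.
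\end{proof}

\section{A conformal metric with zero mass}\label{sect:mass}

Throughout this section, the model functions are those of $\bar g=d\rho^2+a^2g_{S^{n-1}}$. Define $\phi$ by $d\phi/d\rho=(1-\dot a)/a$ and $\phi=0$ at the origin. It is a smooth radial function, hence a smooth function of $v\in[\bar s,\infty)$. The function $y=e^\phi a$ satisfies $\dot y/y=1/a$. It follows that $y$ is comparable to $\rho^{1/c}$ at infinity, and that
\[
e^{2\phi}\bar g=dy^2+y^2g_{S^{n-1}}
\]
is the complete Euclidean metric.

\begin{lemm}\label{lemm:conformal}
There is a positive function $A$ on $[\bar s,\infty)$ such that, on any gradient expander with $v\geq\bar s$, the scalar curvature of $\tilde g=e^{2\phi(v)}g$ is
\[
\tilde R=e^{-2\phi(v)}A(v)\left(u-U_{\bar s}(v)\right).
\]
\end{lemm}

\begin{proof}
With primes denoting $v$-derivatives, set
\[
z=1-2(n-1)\phi',\qquad A=z+2(n-1)\phi''+(n-1)(n-2)\phi'^2 .
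\]
By \eqref{eq:ids},
\[
e^{2\phi}\tilde R=R-2(n-1)\Delta\phi-(n-1)(n-2)|\nabla\phi|^2=Au-\frac n2-(A-z)v .
\]
On the Bryant soliton this vanishes, so the right side is zero for $u=U_{\bar s}(v)$. This gives the stated formula, as well as the identity $Aw=zv-n/2$.

To prove positivity, note that $z'=-2(n-1)\phi''\geq z-A$. Hence
\begin{equation}\label{eq:A}
(Aw)'=z+vz'\geq(1+v)z-vA .
\end{equation}
Wherever $Aw=0$, we have $z=n/(2v)>0$. At $v=\bar s$, we have $w=0$ and $w'=2\bar s/n$, so \eqref{eq:A} gives $A(\bar s)>0$. At a first zero of $A$, it would give $(Aw)'>0$. This is impossible, as $Aw>0$ just before that point.
\end{proof}

We will use the positive mass theorem in the following form. \emph{Consider a complete connected manifold of dimension $n\geq3$ that consists of a compact set and finitely many asymptotically flat ends, and has nonnegative integrable scalar curvature. If one end has zero ADM mass, then the manifold is Euclidean space.} For $n\leq7$ this is due to Schoen--Yau \cite{SY79,Sch}. For all $n$, see \cite{SY22,BW}, and \cite{KWW} for a statement including rigidity. The nonorientable case follows by passing to the orientation cover.

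\begin{prop}\label{prop:rigid}
Let $(M,g,f)$ be a gradient expander in which the complement of a compact set is identified with $\{r>r_0\}\subset\cC$. If $g-\bar g$ and $f-\bar f$ are rapidly decaying, then $(M,g,f)$ is isometric to $(\RR^n,\bar g,\bar f)$.
\end{prop}

\begin{proof}
At infinity, $v\to\infty$ and $vR\to\sigma(\bar s)$. By Proposition \ref{prop:compare} and Lemma \ref{lemm:conformal}, the metric $\tilde g=e^{2\phi(v)}g$ is defined on all of $M$ and has $\tilde R\geq0$.

The derivatives of $\phi$ grow at most polynomially, and $y$ is comparable to a power of $r$. So in the Euclidean coordinates on the end, the difference between $\tilde g$ and the flat metric decays, with all derivatives, faster than any power of $y$. Thus $\tilde g$ is complete and asymptotically flat, $\tilde R$ is integrable, and the mass is zero. By the positive mass theorem, $\tilde R\equiv0$. Hence $u\equiv U_{\bar s}(v)$, and Lemma \ref{lemm:identity} finishes the proof.
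\end{proof}

\section{A relative entropy for the rescaled flow}\label{sect:entropy}

Let $g(t)$ come out of $g_c$. After a parabolic rescaling we may assume $T>1$. By Lemma \ref{lemm:gauss}, each set $\{r\geq\epsilon\}$ is complete for $g(t)$ when $t$ is small, so it is closed in $M$. Choose a smooth function $\eta$ with $\eta=0$ on $[0,\frac12]$ and $\eta=1$ on $[1,\infty)$. The time-dependent vector field $\eta(e^{-\tau/2}r)\frac r2\partial_r$ then extends smoothly by zero to $M$. Its flow $\Psi_\tau$, with $\Psi_0=\mathrm{id}$, acts on $\{r\geq1\}$ as dilation by $e^{\tau/2}$. The metrics
\[
\gamma(\tau)=e^{-\tau}\Psi_\tau^*g(e^\tau),\qquad\tau\leq0,
\]
satisfy
\begin{equation}\label{eq:rescaled}
\partial_\tau\gamma=-2\Ric-\gamma+\sL_Y\gamma ,
\end{equation}
where $Y=Y(\tau)$ equals $\frac r2\partial_r$ on $\{r\geq1\}$. In that region, $\bar g$ is a stationary solution of \eqref{eq:rescaled}. By Lemma \ref{lemm:gauss}, the tensors $\gamma-\bar g$ and $\partial_\tau\gamma$ are rapidly decaying, uniformly in $\tau$.

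The geometry of $\gamma(\tau)$ is also uniformly bounded on $M_0=M\setminus\{r>r_0\}$. Condition (2) and Shi's estimates bound the curvature and all its derivatives. On $\{\sqrt t\leq r\leq r_0\sqrt t\}$, condition (2) gives $g(t)\leq Cg(t/r_0^2)\leq2Cg_c$. Together with (3), this bounds the $\gamma(\tau)$-diameter of $M_0$. Therefore $M_0$ is compact and has bounded volume. The injectivity radius is bounded below on the end, and hence also on $M_0$.

For an arbitrary metric $g$ and function $f$, define
\[
S(g,f)=\Ric+\tfrac12g-\nabla^2f,\qquad P(g,f)=2\Delta f+|\nabla f|^2-R-f-n .
\]
Both vanish exactly when $(g,f)$ is a normalized gradient expander. The contracted Bianchi identity gives
\begin{equation}\label{eq:bianchi}
\Div_fS=-\tfrac12dP .
\end{equation}
Consider a variation $(\delta g,\delta f)=(h,\psi)$, and put $\nu=\psi+\frac12\tr h$, so that $\delta(e^fdV)=\nu e^fdV$. With $L=\Delta_f+2\Rm$, the standard variation formulas for $\Ric$ and $\nabla^2f$ give
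\begin{align}
\delta S&=-\tfrac12Lh+\tfrac12(S\circ h+h\circ S)+\tfrac12\sL_{\Div_fh}\,g-\nabla^2\nu,\label{eq:dS}\\
\delta P&=2\Delta_f\nu-\nu+\bangle{h,S}-\Div_f\Div_fh .\label{eq:dP}
\end{align}
Finally, consider the density $\omega(g,f)=(|\nabla f|^2+R+f+n-1)e^fdV$. For compactly supported variations, Perelman's computation \cite[\S1]{Per} gives
\begin{equation}\label{eq:dW}
\delta\int\omega=-\int\left(\bangle{h,S}+\nu P\right)e^fdV .
\end{equation}

\begin{lemm}\label{lemm:potential}
There are smooth functions $f(\tau)$ with $P(\gamma(\tau),f(\tau))=0$. Uniformly in $\tau\leq0$, the function $f-\bar f$ is rapidly decaying, and $f$ and its derivatives are bounded on $M_0$. Moreover, $\tau\mapsto f(\tau)$ is $C^1$ with values in $C^\infty_{\mathrm{loc}}$, and $\partial_\tau f$ is rapidly decaying, locally uniformly in $\tau$.
\end{lemm}

\begin{proof}
Let $f_0$ be a fixed smooth function that vanishes on $M_0$ and equals $\bar f$ for $r\geq r_0+1$. Then $P_0=P(\gamma,f_0)$ is bounded with all derivatives and is rapidly decaying, uniformly in $\tau$. For $f=f_0+2\log\varphi$, the equation to be solved is
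\begin{equation}\label{eq:semilinear}
4\Delta_{f_0}\varphi=(2\log\varphi-P_0)\varphi .
\end{equation}

Fix $0<\kappa<1/6$. We have
\[
\Delta_{f_0}e^{-\kappa r^2}=\left(\kappa(4\kappa-1)r^2+O(1)\right)e^{-\kappa r^2},
\]
which is negative for $r\geq r_1$, with $r_1$ independent of $\tau$. Let $b=e^{-\kappa(r^2-r_1^2)}$ on $\{r\geq r_1\}$, and $b=1$ elsewhere. Then $\Delta_{f_0}b\leq0$ weakly, and $|P_0|\leq C_0b$. For large $C$, it follows that $e^{-Cb}$ is a weak subsolution and $1+Cb$ a weak supersolution of \eqref{eq:semilinear}. Solving on an exhaustion with boundary value $1$, we obtain a solution between them. Thus $|f-f_0|\leq2Cb$.

By the maximum principle, there is only one solution with $f-f_0\to0$ at infinity, so $f$ does not depend on $\kappa$. Interior estimates give the derivative bounds. On the end we apply them on balls of radius $1/r$, which costs only powers of $r$.

The difference quotient $\xi=(f(\tau')-f(\tau))/(\tau'-\tau)$ tends to zero at infinity. With respect to $\gamma(\tau')$, it solves
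\[
2\Delta\xi+\bangle{\nabla f(\tau)+\nabla f(\tau'),\nabla\xi}-\xi=-\frac{P(\gamma(\tau'),f(\tau))-P(\gamma(\tau),f(\tau))}{\tau'-\tau}.
\]
The right side is rapidly decaying, locally uniformly in $\tau,\tau'$. The same barrier, with a larger $r_1$ if necessary, gives $|\xi|\leq Cb$, and derivative bounds follow as before. The limiting linear equation has a unique decaying solution. So $\xi$ converges as $\tau'\to\tau$, and the limit depends continuously on $\tau$.
\end{proof}

From now on, $S=S(\gamma(\tau),f(\tau))$. This tensor is rapidly decaying, and $\Div_fS=0$ by \eqref{eq:bianchi}. The vector field $V=Y-\nabla f$ is also rapidly decaying, and \eqref{eq:rescaled} reads
\begin{equation}\label{eq:modified}
\partial_\tau\gamma=-2S+\sL_V\gamma .
\end{equation}
We measure the failure of the soliton equation by
\[
\cD(\tau)=\int_M|S|^2e^fdV .
\]

\begin{prop}\label{prop:entropy}
We have $\int_{-\infty}^0\cD(\tau)\,d\tau<\infty$.
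\end{prop}

\begin{proof}
For $\varrho\geq r_0$, let $\chi_\varrho=1-\eta(r-\varrho)$, where $\eta$ is extended by zero to negative arguments. Define $(\gamma_\varrho,f_\varrho)$ to be $(\gamma,f)$ on $M_0$, and
\[
(\gamma_\varrho,f_\varrho)=(\bar g,\bar f)+\chi_\varrho\,(\gamma-\bar g,f-\bar f)\quad\text{on }\{r>r_0\}.
\]
The truncated relative entropy is
\[
\cE_\varrho(\tau)=\int_{M_0}\omega(\gamma,f)+\int_{\{r>r_0\}}\left(\omega(\gamma_\varrho,f_\varrho)-\omega(\bar g,\bar f)\right).
\]
The last integrand has bounded support, so we may differentiate in $\varrho$ and $\tau$ using \eqref{eq:dW}. Because $(\bar g,\bar f)$ is a soliton, $S(\gamma_\varrho,f_\varrho)$ and $P(\gamma_\varrho,f_\varrho)$ are rapidly decaying, uniformly in $\varrho$ and $\tau$.

The $\varrho$-derivative of $(\gamma_\varrho,f_\varrho)$ is also rapidly decaying, and it is supported in $\{\varrho\leq r\leq\varrho+1\}$. Hence $|\partial_\varrho\cE_\varrho|\leq Ce^{-\varrho^2/20}$. The uniform bounds on $M_0$ give $|\cE_{r_0}(\tau)|\leq C$. Therefore $|\cE_\varrho(\tau)|\leq C$ for all $\varrho\geq r_0$ and $\tau\leq0$.

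On the other hand, as $\varrho\to\infty$, we have locally uniformly in $\tau$
\[
\partial_\tau\cE_\varrho\longrightarrow-\int_M\bangle{\partial_\tau\gamma,S}e^fdV=2\cD(\tau).
\]
Here we used $P=0$, \eqref{eq:modified} and $\Div_fS=0$. Integrating in $\tau$ proves the claim.
\end{proof}

\begin{prop}\label{prop:D}
The function $\cD$ satisfies
\[
\cD'\leq-2\int_M\left(|\nabla S|^2-2\bangle{\Rm(S),S}\right)e^fdV .
\]
In particular, $\cD(\tau)\to0$ as $\tau\to-\infty$.
\end{prop}

\begin{proof}
Write $(\partial_\tau\gamma,\partial_\tau f)=(-2S,\psi)+(\sL_V\gamma,Vf)$. The second summand is an infinitesimal diffeomorphism. It preserves the equation $P=0$ and changes $|S|^2e^fdV$ by a divergence, so we may discard it.

For the first summand, $\nu=\psi-\tr S$ is rapidly decaying. Since $\delta P=0$ and $\Div_fS=0$, formula \eqref{eq:dP} gives $2\Delta_f\nu-\nu=2|S|^2$. By the maximum principle, $\nu\leq0$. Next, \eqref{eq:dS} gives $\delta S=LS-2S\circ S-\nabla^2\nu$. The variation of the inverse metric contributes $4\tr S^3$ to $\delta|S|^2$, and this cancels the cubic term. Thus
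\[
\cD'=\int_M\left(2\bangle{LS,S}-2\bangle{\nabla^2\nu,S}+\nu|S|^2\right)e^fdV .
\]
The middle term integrates to zero and the last is nonpositive. This proves the inequality.

As the curvature is bounded, we get $\cD'\leq C\cD$. Hence $\cD(\tau)\leq C\int_{\tau-1}^\tau\cD$, which tends to zero by Proposition \ref{prop:entropy}.
\end{proof}

\section{Proofs of Theorems \ref{theo:sol} and \ref{theo:flow}}\label{sect:proof}

We need the stability of Bryant's expander in a pointwise form, so that it passes to nearby metrics. Given a pair $(g,f)$, define a quadratic form on symmetric two-tensors by
\[
Q_{g,f}(h)=\begin{cases}
(\Delta f)|h|^2-2\bangle{\Rm(h),h}&\text{if }c\leq1,\\
\bangle{(\nabla^2f-\Ric)\circ h,h}-\bangle{\Rm(h),h}&\text{if }c>1 .
\end{cases}
\]

\begin{lemm}\label{lemm:stable}
For any pair $(g,f)$ and any compactly supported symmetric two-tensor $h$,
\begin{equation}\label{eq:stable}
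\int\left(|\nabla h|^2-2\bangle{\Rm(h),h}\right)e^fdV\geq\int Q_{g,f}(h)\,e^fdV .
\end{equation}
Moreover, there is $\epsilon_0>0$ such that $Q_{\bar g,\bar f}(h)\geq2\epsilon_0|h|^2$ at every point. In particular, Bryant's expander is strictly linearly stable for every $c>0$.
\end{lemm}

Stability was known for $c$ up to slightly more than $1$ \cite{Der15}. For $c>1$ we use a weighted form of Koiso's Bochner formula \cite{Koi}.

\begin{proof}
All integrals are taken against $e^fdV$. For $c\leq1$, \eqref{eq:stable} is the Hardy inequality
\[
0\leq\int|\nabla h+df\otimes h|^2=\int\left(|\nabla h|^2-(\Delta f)|h|^2\right).
\]
For $c>1$, we integrate by parts twice and commute derivatives to get
\[
\int\nabla_ih_{jk}\nabla_jh_{ik}=\int\left(|\Div_fh|^2+\bangle{(\nabla^2f-\Ric)\circ h,h}+\bangle{\Rm(h),h}\right).
\]
The left side is at most $\int|\nabla h|^2$, which gives \eqref{eq:stable}.

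Now work on Bryant's expander, in an orthonormal basis of eigenvectors of $h$ with eigenvalues $h_i$. In terms of the sectional curvatures $K_{ij}$,
\[
\bangle{\Rm(h),h}=\sum_{i\neq j}K_{ij}h_ih_j\leq\sum_ih_i^2\sum_{j\neq i}|K_{ij}| .
\]
We apply Proposition \ref{prop:bryant}(a). If $c\leq1$, the inner sum is $\Ric_{ii}\leq R/2$, and so $Q(h)\geq\frac n2|h|^2$. If $c>1$, the inner sum is $-\Ric_{ii}$, and so $Q(h)\geq\bangle{\nabla^2\bar f\circ h,h}\geq\frac{\bar s}n|h|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:flow}]
Let $(\gamma(\tau),f(\tau))$ be as in Section \ref{sect:entropy}, and let $\tau_i\to-\infty$. By the uniform bounds established there, a subsequence of $(M,\gamma(\tau_i),f(\tau_i))$, based at a fixed point of the end, converges smoothly in the Cheeger--Gromov sense to a complete limit $(M_\infty,g_\infty,f_\infty)$. The limit contains a copy of $\{r>r_0\}$, on which $g_\infty-\bar g$ and $f_\infty-\bar f$ are rapidly decaying. The complement of this end is compact, because the diameter of $M_0$ is uniformly bounded. We have $P(g_\infty,f_\infty)=0$, and $S(g_\infty,f_\infty)=0$ by Proposition \ref{prop:D}. By Proposition \ref{prop:rigid}, the limit is isometric to $(\RR^n,\bar g,\bar f)$.

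We claim that there is $\tau_0$ such that
\[
Q_{\gamma(\tau),f(\tau)}(h)\geq\epsilon_0|h|^2\qquad\text{on $M$ for all }\tau\leq\tau_0 .
\]
By Lemma \ref{lemm:stable} and the uniform rapid decay, this inequality holds on some fixed region $\{r>r_1\}$ for every $\tau$. If it failed at times $\tau_i\to-\infty$, it would therefore fail at points within a bounded distance of the base point. Passing to the limit would contradict Lemma \ref{lemm:stable}. This proves the claim.

By a cutoff argument, \eqref{eq:stable} applies to the rapidly decaying tensor $S$. Proposition \ref{prop:D} then gives $\cD'\leq-2\epsilon_0\cD\leq0$ on $(-\infty,\tau_0]$. Since $\cD\geq0$ and $\cD(\tau)\to0$ as $\tau\to-\infty$, we conclude that $\cD(\tau_0)=0$. Thus $(M,\gamma(\tau_0),f(\tau_0))$ is itself a gradient expander, and it is Bryant's by Proposition \ref{prop:rigid}.

Hence $g(t_0)=\Theta^*\bar g(t_0)$ for $t_0=e^{\tau_0}$ and some diffeomorphism $\Theta$. Complete Ricci flows of bounded curvature are unique both forward \cite{CZ} and backward \cite{Kot10} in time. So $g(t)=\Theta^*\bar g(t)$ for all $t\in(0,T)$.
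\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sol}]
By Lemma \ref{lemm:sol-to-flow} and Theorem \ref{theo:flow}, $g=g(1)=\Theta^*\bar g$. Subtracting the two soliton equations shows that $X-\nabla(\bar f\circ\Theta)$ is a Killing field.
\end{proof}

\appendix
\section{The Bryant family}

The solitons below are those of \cite{Bry}; see also \cite[Appendix A]{Cho}. We give a proof because we need both signs of curvature, and estimates that are locally uniform in the parameter. Dots denote derivatives in $\rho$.

\begin{prop}\label{prop:bryant}
For each $s>0$ there is a complete gradient expander $g=d\rho^2+a(\rho)^2g_{S^{n-1}}$, $f=f(\rho)$, on $\RR^n$ with $u=v=s$ at the origin. It has the following properties.
\begin{enumerate}
\item[(a)] If $s\geq n/2$, its sectional curvature is nonnegative. If $s<n/2$, its sectional curvature is negative and $\nabla^2f\geq\frac sng$.
\item[(b)] It is asymptotic to a cone $g_{c(s)}$, with $a=c(s)\rho+O(1)$. The function $c(s)$ is continuous, tends to $\infty$ as $s\to0$, and tends to $0$ as $s\to\infty$. We have $c(s)\leq1$ exactly when $s\geq n/2$.
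\item[(c)] We have $\dot v>0$ for $\rho>0$. Every smooth radial function is a smooth function of $v\in[s,\infty)$. In particular, $u=U_s(v)$ and $\nabla^2f=\mu g+\beta\,dv\otimes dv$ with $U_s,\mu,\beta$ smooth. The function $U_s(v)$ is jointly continuous in $(s,v)$, and, locally uniformly in $s$,
\[
\lim_{v\to\infty}v\left(U_s(v)-\tfrac n2\right)=\sigma(s)=\tfrac14(n-1)(n-2)\left(c(s)^{-2}-1\right).
\]
\item[(d)] If $s<n/2$, then $U_s'>0$ and $U_s'+U_s''>0$ on $(s,\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
The radial and tangential sectional curvatures are $K_1=-\ddot a/a$ and $K_2=(1-\dot a^2)/a^2$. The soliton equation reads
\begin{equation}\label{eq:warped}
\ddot f=\lambda:=\tfrac12+(n-1)K_1,\qquad\frac{\dot f\dot a}a=\mu:=\tfrac12+K_1+(n-2)K_2 .
\end{equation}
Put $E=K_1-K_2$. Differentiating gives
\begin{equation}\label{eq:K}
\dot K_2=2\frac{\dot a}aE,\qquad(a^nE)\dot{}=-a^n\dot fK_1,\qquad(e^fK_1)\dot{}=-(n-2)e^f\frac{\dot a}aE .
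\end{equation}
Near the origin, in the variable $x=a^2$, this is the system
\[
x\frac{dK_2}{dx}=E,\qquad x\frac{dE}{dx}=-\frac n2E-\frac{x\mu K_1}{2(1-xK_2)} .
\]
It is of Briot--Bouquet type, with exponents $0$ and $-n/2$. So it has a unique analytic solution with $E(0)=0$ and $n(n-1)K_2(0)=s-n/2$, depending analytically on $s$. Defining $f$ by the second equation in \eqref{eq:warped} and $f(0)=s-n/2$, we recover the first equation. This gives a smooth soliton near the origin, which we extend maximally. For $s=n/2$ it is the flat Gaussian soliton, so assume $s\neq n/2$.

The identity $\Delta_fv=v$ says $(a^{n-1}e^f\dot f)\dot{}=a^{n-1}e^fv$. Hence $\dot f>0$ for $\rho>0$. At a first zero of $\dot a$, we would have $\mu=0$ and thus $\ddot a/a=\frac12+(n-2)/a^2>0$, which is impossible. So $\dot a>0$. By \eqref{eq:K}, as long as $K_1$ keeps its initial sign, $E$ has the opposite sign and $e^f|K_1|$ increases. Thus for $\rho>0$,
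\[
0<K_1<K_2\quad\text{if }s>n/2,\qquad K_2<K_1<0\quad\text{if }s<n/2 .
\]
Since $\dot R=-2(n-1)K_1\dot f$, the function $|R|$ decreases. The curvature is therefore bounded, and the solution exists for all $\rho$.

If $s>n/2$, then $\lambda,\mu\in[\frac12,s]$. If $s<n/2$, then $\lambda-\mu=(n-2)E\geq0$ and $\dot\mu=(n-2)\frac{\dot a}aE-\dot fK_1\geq0$, so $\frac sn\leq\mu\leq\lambda\leq\frac12$. This proves (a).

All constants from here on are locally uniform in $s\in(0,\infty)$. By \eqref{eq:warped},
\begin{equation}\label{eq:slope}
(\log\dot a)\dot{}=-\frac{K_1\dot f}\mu=\frac{\dot u}{2(n-1)\mu}.
\end{equation}
As $u$ is monotone and bounded, $\dot a$ is bounded above and below and converges to some $c(s)>0$. Hence $K_2$, $K_1$ and $R$ are $O(\rho^{-2})$. Then \eqref{eq:slope} gives $\dot a=c(s)+O(\rho^{-2})$. It follows that $c(s)$ is continuous, that $a=c(s)\rho+O(1)$, and that the soliton is asymptotic to $g_{c(s)}$. Now $u$ runs from $s$ to $n/2$, and $0<(n-1)\mu<u$. Integrating \eqref{eq:slope}, we see that $\log c(s)$ has the sign of $n/2-s$, and that
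\[
|\log c(s)|\geq\tfrac12\left|\log(2s/n)\right| .
\]
This proves (b).

We have $\dot f=\rho/2+O(1)$. The last equation in \eqref{eq:K} gives $(e^fK_1)\dot{}=O(e^f\rho^{-3})$, so $K_1=O(\rho^{-4})$. Since $v=\rho^2/4+O(\rho)$, we obtain $vR=\sigma(s)+O(\rho^{-1})$. At the origin $\ddot v=s/n>0$, so $v$ and $\rho^2$ are smooth functions of each other there. The function $\beta=(\lambda-\mu)/|\nabla v|^2$ is smooth, because the numerator vanishes at $v=s$ and the denominator has a simple zero there. The joint continuity of $U_s(v)$ follows from continuous dependence on $s$. This proves (c).

Finally, $U_s'=\dot R/\dot f=-2(n-1)K_1$, and \eqref{eq:K} gives
\[
U_s'+U_s''=2(n-1)(n-2)\frac{\dot a}{a\dot f}E .
\]
Both quantities are positive on $(s,\infty)$ when $s<n/2$, which is (d).
\end{proof}

\end{document}
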